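\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\real{{\mathbb R}}
\def\integer{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\Leb{{\rm Leb}}
\def\BB{{\mathcal B}}
\def\GG{{\mathcal G}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\MM{{\mathcal M}}
\def\OO{{\mathcal O}}
\def\RR{{\mathcal R}}
\def\SS{{\mathcal S}}
\def\UU{{\mathcal U}}
\def\XX{{\mathcal X}}

\begin{document}
\title[The essential decorrelation radius]
{The essential decorrelation radius of Anosov diffeomorphisms:
typical maps in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the essential decorrelation radius of almost every transitive
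$C^\infty$ Anosov diffeomorphism, in any dimension $d$, for observables in the
Sobolev space $H^r$, $r>d/2$. The answer is a variational formula which
expresses square root cancellation between the branches of the dynamics.
We also show, for every $C^\infty$ Anosov diffeomorphism, that the essential
decorrelation radius is the infimum of the essential spectral radii of the
transfer operator over Banach spaces of distributions, as Baladi expected.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a transitive $C^\infty$ Anosov diffeomorphism of a compact connected
Riemannian manifold $\XX$ of dimension $d=d_u+d_s$, where $d_u=\dim E^u$ and
$d_s=\dim E^s$. The transfer operators
$$
\LL\varphi=\varphi\circ T\,,\qquad
\MM\varphi=\Bigl(\frac{\varphi}{|\det DT|}\Bigr)\circ T^{-1}
$$
are adjoint for $\langle\varphi,\psi\rangle=\int\varphi\bar\psi\,d\Leb$.
Let $E$ be a H\"older space $C^r$ or a Sobolev space $H^r$, with $r>0$. The
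\emph{essential decorrelation radius} $\hat\rho(E)$ is the infimum of the
$\rho>0$ for which there are a polynomial $p\ne0$ and a constant $C$ with
\begin{equation}\label{def}
|\langle p(\LL)\LL^n\varphi,\psi\rangle|\le C\rho^n\|\varphi\|_E\|\psi\|_E\,,
\qquad n\ge0,\quad \varphi,\psi\in E\,.
\end{equation}
It gives the best possible remainder when $\langle\varphi\circ T^n,\psi\rangle$
is expanded over finitely many Ruelle resonances. The first term of this
expansion describes convergence to the SRB measure.

For an ergodic measure $\nu$, let $h_\nu$ be its entropy, $J_\nu$ the sum of
its positive Lyapunov exponents, $\chi^u_\nu$ its smallest positive exponent,
and $-\chi^s_\nu$ its largest negative exponent. Baladi \cite{B} estimated the
essential spectral radius of $\LL$ on anisotropic Sobolev spaces when one
foliation is smooth, and compared the result with Kitaev's bound \cite{Ki} for
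dynamical determinants. After \cite{BKL,GL}, Baladi and Tsujii
\cite[Theorem 1.1]{BT} reached Kitaev's expression with no assumption on the
foliations. Their theorem gives
\begin{equation}\label{BT}
\hat\rho(C^r)\le Q(r):=\exp\sup_\nu
\bigl\{h_\nu-J_\nu-r\min(\chi^u_\nu,\chi^s_\nu)\bigr\}\,.
\end{equation}
They believed their estimate to be optimal, by analogy with the exact formulas
\cite{CI,GLa} for expanding maps acting on $C^r$. However, an essential spectral
radius depends on the Banach space, while $\hat\rho$ depends only on the map
and the observables. The last open problem of \cite[Remark 1.3]{B}, motivated
by \cite{CE,AGT}, concerns this difference. It predicts that $\hat\rho$ is the
best essential spectral radius over all admissible spaces, and that it can lie
below the bounds given by the usual ones.

\medskip

Our main result (Theorem~\ref{main}) determines $\hat\rho(H^r)$ in every
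dimension. For almost every $T$, and all $r>d/2$, it is equal to
\begin{equation}\label{formula}
\rho_*(r):=\exp\sup_\nu\Bigl\{\frac{h_\nu}2-J_\nu-
\min\Bigl(\bigl(r-\tfrac{d_u}2\bigr)\chi^u_\nu,\,
\bigl(r-\tfrac{d_s}2\bigr)\chi^s_\nu\Bigr)\Bigr\}\,.
\end{equation}
``Almost every'' refers to a random $C^\infty$ perturbation of an arbitrary
transitive Anosov diffeomorphism (Subsection~\ref{prel}), in the spirit of
prevalence \cite{HK}. In particular the formula holds on a $C^\infty$ dense
set. We assume no bunching, no domination inside $E^u$ or $E^s$, and no
regularity of the foliations.

In the appendix we prove the first prediction of \cite{B}, with the definition
\eqref{def}, for every $T$ and for both $C^r$ and $H^r$ (Theorem~\ref{banach}).
Thus, for typical $T$, no Banach space between $H^r$ and $H^{-r}$ gives an
essential spectral radius below $\rho_*(r)$, and some come arbitrarily close.
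For H\"older observables, Corollary~\ref{holder} shows that \eqref{BT} is
typically strict near non-conformal automorphisms of the three-torus.

\medskip

Formula \eqref{formula} has the following meaning. Decompose $\varphi\circ T^n$
according to the branches of $T^n$. There are about $e^{nh_\nu}$ branches with
statistics $\nu$. Each gives a piece of mass $e^{-nJ_\nu}$, whose longest
wavelength is $\delta=e^{-n\chi_\nu^u}$, and whose squared $H^{-r}$ norm is
about $e^{-2nJ_\nu}\delta^{2r-d_u}$. Adding these squares, and doing the same
for $\MM$, gives $\rho_*(r)^{2n}$. If the unstable exponents are unequal,
exponentially many pieces can be superposed in one ball of radius $\delta$, so
their orthogonality has to come from cancellation. We obtain it by averaging
over a perturbation supported near a point which one branch visits only once
(Lemma~\ref{average}). Families of branches with no such point are rare
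(Lemma~\ref{count}).

Keeping only the squares is Berry's diagonal approximation \cite{Be}. It
underlies a conjecture of Faure and Weich \cite{FW} on partially expanding
maps, and Gossart \cite{Go} justified it for flat traces with a multiscale
random roof function. Here the hyperbolic map itself is random, and there is
no conserved frequency. We also use the description of resonances through
escape in the cotangent bundle from \cite{FRS}. The coding in
Lemma~\ref{count} is borrowed from \cite{ZL}.

\medskip

Three questions are left open.

\begin{remark}[H\"older observables]
We only prove $\rho_*(r+d/2)\le\hat\rho(C^r)\le\rho_*(r)$. The exact value
should involve adding squares inside each ball of radius $\delta$, and then
summing the square roots over the balls. We do not know if this is a pressure.
\end{remark}

\begin{remark}[Other settings]
We do not treat $r\le d/2$, or perturbations constrained to preserve volume.
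Our correlations are integrals against Lebesgue measure. When the SRB measure
is singular, integrating against it may change the formula.
\end{remark}

\begin{remark}[Exceptional maps]
The formula does not hold for all $T$. For a product of two automorphisms of
the two-torus with unstable eigenvalues $\lambda_1>\lambda_2>1$, the Fourier
modes of the second factor give $\hat\rho(H^r)\ge\lambda_2^{-r}$, whereas
$\rho_*(r)=\lambda_2^{-r}(\lambda_2/\lambda_1)^{1/2}$. Is there a geometric
description of the exceptions?
\end{remark}

\section{Computing the essential decorrelation radius}

\subsection{Preliminaries}\label{prel}
Fix a transitive $C^\infty$ Anosov diffeomorphism $T_0$, and $r>d/2$. For each
large integer $\ell$, called a \emph{level}, let $Z_\ell$ be a maximal
$2^{-\ell}$-separated subset of $\XX$. For $z\in Z_\ell$, let $\zeta_{\ell,z}$
be equal to $1$ on $B(z,2\cdot2^{-\ell})$ and supported in
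$B(z,3\cdot2^{-\ell})$, with $C^k$ norm $O(2^{k\ell})$ for each $k$. Set
$$
V_\omega(x)=\sum_\ell2^{-\ell^2}\sum_{z\in Z_\ell}\zeta_{\ell,z}(x)
\bigl(b_{\ell,z}+B_{\ell,z}(x-z)\bigr)\,,\quad
T_\omega(x)=T_0\bigl(\exp_x\sigma V_\omega(x)\bigr)\,.
$$
Each term of the vector field $V_\omega$ is written in a chart around $z$,
taken from a fixed finite atlas. The entries of the vectors $b_{\ell,z}$ and of
the matrices $B_{\ell,z}$ are independent, with a common $C^\infty$ density
supported in $[-1,1]$. Together they form $\omega$. We take $\sigma>0$ small.
Then the $T_\omega$ are transitive Anosov diffeomorphisms, and they form a
bounded family in every $C^k$.

To treat $\LL$ and $\MM$ together, let $(S,\KK)$ be either $(T_\omega,\LL)$ or
$(T_\omega^{-1},\MM)$. So $\KK\varphi=g\cdot\varphi\circ S$ with $g>0$. Let
$E^+$ be the unstable bundle of $S$, let $d_+=\dim E^+$ and $d_-=d-d_+$, and let
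$\chi_\nu$ be the smallest positive exponent of $\nu$ for $S$. Put
\begin{equation}\label{P}
P(S)=\sup_\nu\bigl\{h_\nu-2J_\nu-(2r-d_+)\chi_\nu\bigr\}\,,
\end{equation}
where $J_\nu$ always refers to $T_\omega$. Then $\rho_*(r)$ is the larger of
the two numbers $e^{P(S)/2}$.

Using an adapted metric, choose finitely many small charts
$\kappa_i:V_i\to(-1,1)^d$, with coordinates
$(x^+,x^-)\in\real^{d_+}\times\real^{d_-}$, in which $E^+$ is almost
horizontal, the stable bundle of $S$ is almost vertical, and changes of chart
have derivatives close to block diagonal isometries. The same charts serve for
both choices of $S$. There is $\lambda>1$ such that $\xi=DS^{tr}\eta$ satisfies
\begin{equation}\label{cone}
|\xi^+|\ge\lambda^2|\eta^+|\quad\text{and}\quad|\xi^-|\le\lambda^{-2}|\xi^+|
\qquad\text{whenever }|\eta^-|\le|\eta^+|\,.
\end{equation}
We use shadowing, structural stability and the graph transform \cite{KH}. In
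particular there is $\epsilon_0>0$ with the following property: two finite
$\delta$-pseudo-orbits which stay $\epsilon_0$-close, and are $\delta$-close at
both ends, are $O(\delta)$-close at all times.

The estimates involve a small number $\gamma>0$ and a large integer $n$. Set
$$
\ell=\lfloor n^{1/3}\rfloor\,,\qquad\tau=4^{-\ell}\,,\qquad s=5\cdot2^{-\ell}\,.
$$
Note that $2^{\ell^2}$ and $\tau^{-1}$ are $e^{o(n)}$. Constants never depend
on $n$, and those occurring in exponents do not depend on $\gamma$. A quantity
is \emph{negligible} if it is $O(e^{-Kn})$ for every $K$, uniformly in the other
data. For functions and operators this refers to the $L^2$ norm. A sum of
$e^{O(n)}$ negligible terms is negligible. A \emph{cutoff} is a function with
values in $[0,1]$ whose $C^k$ norm is $O(\tau^{-k})$ for each $k$.

\subsection{Outgoing waves}
For $\alpha=(i,\eta)$, with $\eta\in\integer^d$, let
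$e_\alpha=\vartheta_i\exp(\sqrt{-1}\,\eta\cdot\kappa_i)$. The functions
$\vartheta_i\in C^\infty_c(V_i)$ are obtained from a quadratic partition of
unity, normalised so that $u=\sum_\alpha\langle u,e_\alpha\rangle e_\alpha$ for
$u\in L^2$. Let $\OO(\Omega)$ be the set of $\alpha$ with
$|\eta^+|\ge\max(|\eta^-|,\Omega)$.

\begin{definition}
A function is \emph{$\Omega$-outgoing} if it is the sum of a negligible
function and of $\sum_{\alpha\in\OO(\Omega)}c_\alpha e_\alpha$, with
$\|c\|_{\ell^2}=e^{O(n)}$.
\end{definition}

Fix $k\in C_c^\infty(\real^{d_+})$ with $k\ge0$ and $\int k=1$, and put
$k_\delta=\delta^{-d_+}k(\cdot/\delta)$. If $u$ is supported well inside a
chart, let $\SS_\delta u$ be its convolution with $k_\delta$ in the variable
$x^+$. By Plancherel's theorem,
\begin{equation}\label{norm}
c\|u\|^2_{H^{-r}}\le\|u\|_*^2:=
\sum_{\delta=1,\frac12,\frac14,\dots}\delta^{2r}\|\SS_\delta u\|_{L^2}^2
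\le C\|u\|_{L^2}^2\,.
\end{equation}

\begin{lemma}[Escape to high frequencies]\label{escape}
Let $\Omega\ge e^{\gamma n}$, and let $\theta,\theta'$ be cutoffs.

\noindent(1) The matrix $\langle\theta\KK(\theta'e_\alpha),e_\beta\rangle$, with
$\alpha\in\OO(\Omega)$ and $\beta\notin\OO(\lambda\Omega)$, is a negligible
operator on $\ell^2$. Hence $\theta\KK\theta'$ maps $\Omega$-outgoing functions
to $\lambda\Omega$-outgoing functions, and this may be iterated $O(n)$ times.

\noindent(2) If $u$ is $\Omega$-outgoing, $\theta$ is supported well inside a
chart, $\delta^{-1}=e^{O(n)}$ and $\delta\Omega\ge e^{\gamma n}$, then
$\SS_\delta(\theta u)$ is negligible.
\end{lemma}

\begin{proof}
Let $\eta$ and $\xi$ be the frequencies of $\alpha$ and $\beta$. By
\eqref{cone}, the phase in (1) has gradient at least $c(|\eta|+|\xi|)$. Each
integration by parts gains $C\tau^{-1}(|\eta|+|\xi|)^{-1}$, so the entries are
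$O((|\eta|+|\xi|)^{-K})$ for all $K$. Iteration is allowed because the full
matrices are uniformly bounded on $\ell^2$. For (2), the phase of $e_\alpha$
has $x^+$-gradient at least $c|\eta|$ in any chart, and each integration by
parts gains $C(\min(\delta,\tau)|\eta|)^{-1}$.
\end{proof}

\subsection{Words and cancellation}\label{words}
In this subsection we work near a fixed parameter $\omega^0$. Let $S_0$ be the
corresponding map, and let $P=P(S_0)$. For $N\ge1$ define
\begin{align*}
j_N(x)&=\frac1N\sum_{i<N}\log\bigl|\det DT_{\omega^0}|_{E^u}\bigr|(S_0^ix)\,,\\
\chi_N(x)&=-\frac1N\log\bigl\|(DS_0^N(x)|_{E^+})^{-1}\bigr\|\,,\qquad
\Psi_N=-2j_N-(2r-d_+)\chi_N\,.
\end{align*}
Since $2r>d_+$, the sequence $N\Psi_N$ is subadditive. Along powers of $2$, the
upper semicontinuous functions $\nu\mapsto h_\nu+\int\Psi_N\,d\nu$ decrease to
an affine function with maximum $P$. So the topological pressure of $\Psi_N$
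tends to $P$. Comparing $\Psi_N$ with the Birkhoff averages of a fixed
$\Psi_{N_0}$ gives $\limsup_N\max\Psi_N\le P$. Fix a large $N$ such that the
pressure and the maximum of $\Psi_N$ are at most $P+\gamma$. Fix
$\epsilon_1<\epsilon_0/10$ such that $\Psi_N$ varies by at most $\gamma$ on
balls of radius $\epsilon_1$.

Let $\UU$ be a small neighbourhood of $\omega^0$, defined by conditions on
finitely many levels. We shall shrink it finitely many times. For
$\omega\in\UU$, the map $S$ is conjugate to $S_0$ by a homeomorphism close to
the identity. So, for large $q$, it has a $(q,\epsilon_1)$-spanning set $E_q$
with
\begin{equation}\label{span}
\sum_{z\in E_q}\exp\sum_{j<q}\Psi_N(S^jz)\le e^{q(P+3\gamma)}\,.
\end{equation}

For large $n$, the set $\UU$ does not constrain the level $\ell$. \emph{We
freeze all other levels}, and write $\EE$ for the expectation over the level
$\ell$. Let $S'$ be the map obtained by setting the parameters of level $\ell$
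to zero. Its distance to $S$ is $O(2^{-\ell^2})$.

Let $1\le t\le n$, and let $\theta_0,\theta_1$ be cutoffs supported in balls
$B(x_*,\tau)$ and $B(y_*,\tau)$. Choose a maximal family of $S'$-orbit segments
$w=(w_0,\dots,w_t)$ from $B(x_*,2\tau)$ to $B(y_*,2\tau)$, any two of which are
more than $\epsilon_0/2$ apart at some time. Its elements are called
\emph{words}. There are $e^{O(n)}$ words, and they do not depend on the level
$\ell$.

By shadowing, each $S$-orbit from $B(x_*,\tau)$ to $B(y_*,\tau)$ stays
$\epsilon_0$-close to some word, and therefore $C_0\tau$-close to it, for a
constant $C_0\ge1$. It does not stay $2C_0\tau$-close to any other word. Let
$\theta_z$ be a cutoff equal to $1$ on $B(z,C_0\tau)$ and supported in
$B(z,2C_0\tau)$. We obtain the exact decomposition
\begin{equation}\label{decomp}
\theta_0\KK^t\theta_1=\sum_w\KK_w\,,\qquad
\KK_w=\theta_0K_0\cdots K_{t-1}\theta_1\,,\qquad
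K_j=\theta_{w_j}\KK\,\theta_{w_{j+1}}\,.
\end{equation}
To a word, or a segment of a word, we attach the weights
$$
m(w)=e^{-\sum_jj_N(w_j)}\,,\quad\Lambda(w)=e^{\sum_j\chi_N(w_j)}\,,\quad
W(w)=m(w)^2\Lambda(w)^{d_+-2r}\,.
$$
Thus $W(w)=\exp\sum_j\Psi_N(w_j)$.

We recall what the graph transform gives. Let $w$ be a segment of a word, of
length $t$. Fix charts around $w_0$ and $w_t$, and let $D=\{x^-={\rm const}\}$
be a horizontal disc passing within $O(\tau)$ of $w_0$. There is an
\emph{inverse branch} $F$, from the ball of radius $\tau^{1/2}$ about $w_t^+$
into $D$, with these properties.
\begin{itemize}
\item[(F1)] $(S^tF(y))^+=y$, and the image of $F$ contains each point of $D$
whose orbit stays $2C_0\tau$-close to $w$. The orbit of $F(y)$ stays within
$C(|y-w_t^+|+{\rm dist}(w_0,D)+2^{-\ell^2})$ of $w$.
\item[(F2)] $F=F_0\circ\cdots\circ F_{t-1}$, where the $F_j$ have uniformly
bounded $C^2$ norms. The norm of $D(F_i\circ\cdots\circ F_{j-1})$ is comparable
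to $\|(DS^{j-i}|_{E^+})^{-1}\|$ at the corresponding point of the orbit.
\item[(F3)] The function $\Delta(y)=|\det DF(y)|\prod_{j<t}g(S^jF(y))$ lies
between $e^{-\gamma n}m(w)$ and $e^{\gamma n}m(w)$.
\end{itemize}
For (F3), note that for both choices of $S$ the function $\Delta$ is comparable
to the inverse of the unstable Jacobian of $T_\omega$ along the orbit segment,
and take $\UU$ small.

\begin{lemma}[Frequency along a word]\label{freq}
If $u$ is $\Omega$-outgoing, with $\Omega\ge e^{\gamma n}$, then $\KK_wu$ is
$e^{-2\gamma n}\Lambda(w)\Omega$-outgoing.
\end{lemma}

\begin{proof}
If $|\eta^-|\le|\eta^+|$, the restriction of $\eta$ to $E^+$ has norm comparable
to $|\eta|$. So, for $\UU$ small, $(DS^N)^{tr}$ at a point close to $w_j$
multiplies $|\eta^+|$ by at least $c\,e^{N\chi_N(w_j)}$, with $c$ independent of
$N$. We may assume that $c\ge2e^{-\gamma N}$. The proof of
Lemma~\ref{escape}(1) then shows that $K_j\cdots K_{j+N-1}$ multiplies $\Omega$
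by $e^{N(\chi_N(w_j)-\gamma)}\ge1$. Group the factors of $\KK_w$ into blocks of
length $N$, choosing the offset which maximises the sum of the
$N\chi_N(w_j)$. This sum is at least $\log\Lambda(w)-O(N)$. Apply
Lemma~\ref{escape}(1) to the remaining factors.
\end{proof}

Let $(w^1,\dots,w^q)$ be a tuple of words, not necessarily distinct. A position
$(i,j)$ with $1\le j\le t-1$ is \emph{isolated} if $w^i_j$ is at distance more
than $s$ from $w^{i'}_{j'}$ for all $(i',j')\ne(i,j)$. The tuple is
\emph{paired} if it has no isolated position.

\begin{lemma}[Averaging at an isolated position]\label{average}
If $(i,j)$ is isolated, there is a parameter $b=b_{\ell,z}$ which occurs in only
one factor $K_{j'}$ of $\KK_{w^i}$, and in no $\KK_{w^{i'}}$ with $i'\ne i$. The
average $\RR=\EE_bK_{j'}$ over $b$ has a smooth kernel, whose derivatives of
each order are $e^{o(n)}$. If $u$ is $e^{\gamma n}$-outgoing and independent of
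$b$, then $\EE_b\KK_{w^i}u$ is negligible.
\end{lemma}

\begin{proof}
Take $z\in Z_\ell$ within $2^{-\ell}$ of $w^i_j$. Then $\zeta_{\ell,z}=1$ on the
support of $\theta_{w^i_j}$, and $\zeta_{\ell,z}=0$ on the supports of the
cutoffs at all other positions. The operator $\theta_x\LL\theta_y$, and hence
its adjoint $\theta_y\MM\theta_x$, depends only on the restriction of
$T_\omega$ to the support of $\theta_x$. This proves the first claim, with
$j'=j$ for $\LL$ and $j'=j-1$ for $\MM$.

For $x$ in the support of $\theta_{w^i_j}$, the equation $y=T_\omega(x)$ is
solved by
$$
b=\sigma^{-1}2^{\ell^2}\bigl(\exp_x^{-1}(T_0^{-1}y)-v(x)\bigr)\,,
$$
where $v$ does not depend on $b$ and is bounded in every $C^k$. Since $b$ has a
smooth compactly supported density, the change of variables from $b$ to $y$
gives the claim on the kernel for $\LL$. For $\MM$ the kernel is transposed.

Finally, $\EE_b\KK_{w^i}$ is obtained by replacing $K_{j'}$ by $\RR$ in
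\eqref{decomp}. By Lemma~\ref{escape}(1), the function to which $\RR$ is applied
is $e^{\gamma n}$-outgoing, up to multiplication by a cutoff. Integration by
parts shows that its image under $\RR$ is negligible.
\end{proof}

\begin{lemma}[Counting paired tuples]\label{count}
For $q=2$ and $q=4$,
$$
\sum_{(w^1,\dots,w^q)\ {\rm paired}}\ \prod_{i=1}^qW(w^i)^{1/2}
\le e^{C\gamma n}e^{qtP/2}\,.
$$
\end{lemma}

\begin{proof}
Put $\tilde\Psi=\Psi_N-P-3\gamma\le0$. Let $L\ge2$ be a Lipschitz constant for
all the maps $S^{\pm1}$, and let $a=\lfloor\ell/(4\log_2L)\rfloor$, so that
$nL^{2a}s\to0$. Cut the times $1,\dots,t-1$ of each word into blocks of length
$a$, leaving fewer than $a$ times at the end. Order the positions
lexicographically. A position is \emph{repeated} if its point is within $2s$ of
the point at an earlier position. A block is \emph{new} if it contains no
repeated position.

Consider a paired tuple. Each position in a new block has a partner within
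distance $s$. This partner comes later, so it is repeated and lies in no new
block. Points at distinct positions of new blocks are more than $2s$ apart, so
their partners are distinct. Since $\tilde\Psi$ is continuous and nonpositive,
\begin{equation}\label{half}
\frac12\sum_{\text{all positions}}\tilde\Psi(w^i_j)\le
\sum_{\text{new blocks}}\tilde\Psi(w^i_j)+o(n)\,.
\end{equation}

We encode the tuple as follows. For a new block, record a point of the spanning
set $E_a$ of $S'$ whose orbit is $\epsilon_1$-close to the block. For any other
block, record a repeated position $(i,j)$ in it, and an earlier position
$(i',j')$ within $2s$ of it. There are at most $n^2$ such pointers per block.

The code determines the tuple. Indeed, compare two tuples with the same code,
position by position. In a new block they are $2\epsilon_1$-close. All words
start and end in the same balls, so within $a$ iterates of an end the
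corresponding $S'$-orbits are $4\tau L^a$-close. In a block with a pointer,
$w^i_{j+h}$ is within $2sL^a$ of $(S')^hw^{i'}_{j'}$ for $|h|<a$. The latter
point either occupies an earlier position than $(i,j+h)$, or lies within $a$
iterates of an end. By induction, all distances are at most
$2\epsilon_1+4\tau L^a+4q(n+1)sL^a<\epsilon_0/2$. Hence the tuples coincide.

By \eqref{half} and \eqref{span}, the sum over all codes of the exponential of
the left-hand side of \eqref{half} is at most $e^{C\gamma n}(1+n^2)^{qn/a}$.
The last factor is $e^{o(n)}$.
\end{proof}

\subsection{The essential decorrelation radius on $H^r$}

\begin{theorem}\label{main}
Let $T_0$ be a transitive $C^\infty$ Anosov diffeomorphism of a compact
$d$-dimensional manifold, and let $\sigma$ be small. For almost every $\omega$,
the map $T_\omega$ satisfies $\hat\rho(H^r)=\rho_*(r)$ for all $r>d/2$.
\end{theorem}

We shall use one consequence of \cite[Theorem 1.1]{BT}:
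\begin{itemize}
\item[(R)] For each $\rho>0$ there are $K$ and a Banach space of distributions,
containing $C^K$ and contained in the dual of $C^K$, on which $\LL$ is bounded
with essential spectral radius less than $\rho$.
\end{itemize}
In particular \eqref{def} holds for this $\rho$, with $E=C^K$ and some $p$.

The theorem follows from the next two lemmas, proved in \S\ref{proofup} and
\S\ref{prooflow}. Both hold for the two choices of $(S,\KK)$. Put
$Q_\Omega=\sum_{|\eta|\le\Omega}\langle\cdot,e_\alpha\rangle e_\alpha$.

\begin{lemma}[Square root cancellation]\label{upper}
Let $\gamma>0$ be small. For almost every $\omega$, all large $n$, and
$0\le t\le n$,
$$
\sum_{\alpha\in\OO(e^{\gamma n})}\|\KK^te_\alpha\|_{H^{-r}}^2
\le e^{C\gamma n}e^{tP(S)}\,.
$$
\end{lemma}

\begin{lemma}[No further cancellation]\label{lower}
Let $\epsilon>0$ be small, and let $\gamma$ be small compared with $\epsilon$.
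For almost every $\omega$ and all large $n$, there are an
$e^{\gamma n}$-outgoing function $\varphi$ and $1\le\Omega\le e^{Cn}$ such that
$$
\|\varphi\|_{H^r}\le e^{C\epsilon n}\,,\qquad
\|Q_\Omega\KK^n\varphi\|_{L^2}\ge\Omega^re^{nP(S)/2-C\epsilon n}\,.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main} using Lemmas~\ref{upper} and~\ref{lower}]
Since $\hat\rho(H^r)$ is monotone in $r$ and $\rho_*(r)$ is continuous, it is
enough to treat one value of $r$. We let $\gamma$ and $\epsilon$ tend to zero
along sequences.

\emph{Upper bound.} Let $\rho>\rho_*(r)$. Take $K\ge r$ and $p$ from (R), and
put $L_m=p(\LL)\LL^m$. Split the sum
$\sum_\alpha\langle\cdot,e_\alpha\rangle e_\alpha$ as ${\rm Id}=A+A^-+A^0$. Here
$A$ contains the indices in the set $\OO(e^{\gamma n})$ associated with $\LL$,
and $A^-$ contains the remaining indices in the set $\OO(e^{\gamma n})$
associated with $\MM$. The indices in $A^0$ satisfy $|\eta|\le2e^{\gamma n}$.
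Lemma~\ref{upper} and duality give, for $t\le n$,
\begin{equation}\label{inout}
\|\LL^tA\|_{L^2\to H^{-r}}+\|A^-\LL^t\|_{H^r\to L^2}\le e^{C\gamma n}\rho^t\,.
\end{equation}
With $A'={\rm Id}-A$, a telescoping sum gives
$$
\LL^n=\LL^nA+A'\LL^n+\sum_{t=0}^{n-1}\LL^t(A\LL A'-A'\LL A)\LL^{n-1-t}\,.
$$
The operator $A'\LL A$ is negligible by Lemma~\ref{escape}(1). Multiply on the
right by $p(\LL)$, write $A'=A^-+A^0$, and use \eqref{inout}. For large $n$ we
get
\begin{equation}\label{key}
\|L_n\varphi\|_{H^{-r}}\le e^{C\gamma n}\rho^n\Bigl(\|\varphi\|_{H^r}+
\max_{m\le n,\ |\eta|\le2e^{\gamma n}}\rho^{-m}
|\langle L_m\varphi,e_\alpha\rangle|\Bigr)\,.
\end{equation}
We use \eqref{key} twice. If $\varphi\in C^K$, the maximum is
$O(e^{K\gamma n}\|\varphi\|_{C^K})$ by (R). Since $\gamma$ is arbitrary,
$\|L_n\|_{C^K\to H^{-r}}=O(\rho_1^n)$ for each $\rho_1>\rho$. Exchanging $\LL$
and $\MM$ gives the same bound for the adjoint $L_n^*$. Hence
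$$
|\langle L_m\varphi,e_\alpha\rangle|\le
C\rho_1^m\|\varphi\|_{H^r}\|e_\alpha\|_{C^K}\,,\qquad\varphi\in H^r\,.
$$
Insert this in \eqref{key}, with $\rho_1$ in place of $\rho$. It follows that
$\|L_n\|_{H^r\to H^{-r}}=O(\rho_2^n)$ for each $\rho_2>\rho_1$. Thus
$\hat\rho(H^r)\le\rho_*(r)$.

\emph{Lower bound.} Suppose that \eqref{def} holds on $H^r$ for some $\rho$.
Taking adjoints if necessary, $\|p(\KK)\KK^m\|_{H^r\to H^{-r}}=O(\rho^m)$ for
some $p\ne0$. Choose $\rho_1>\rho$ which is not the modulus of a root of $p$.
Take $\varphi$ and $\Omega$ from Lemma~\ref{lower}, and set
$v_m=Q_\Omega\KK^m\varphi$ and $\Theta=\Omega^re^{C\epsilon n}$. Let $\Sigma$ be
the shift on sequences. Since $\|Q_\Omega\|_{H^{-r}\to L^2}\le C\Omega^r$, we
have $(p(\Sigma)v)_m=O(\Theta\rho_1^m)$ in $L^2$ for all $m$, and
$v_m=O(\Theta)$ for $m\le\deg p$. Choose $m_1\ge n$, with $m_1=O(n)$ and
$\lambda^{m_1}>\Omega$. By Lemma~\ref{escape}(1), $v_m$ is negligible for
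$m_1\le m\le m_1+\deg p$.

We remove the linear factors of $p$ one at a time. If $p(z)=(z-z_1)p_1(z)$, then
$v'=p_1(\Sigma)v$ satisfies $v'_{m+1}=z_1v'_m+O(\Theta\rho_1^m)$. Solve this
recursion forward from $0$ if $|z_1|<\rho_1$, and backward from $m_1$ otherwise.
In both cases $v'_m=O(\Theta\rho_1^m)$ for $m\le m_1$. After $\deg p$ steps we
obtain $v_n=O(\Theta\rho_1^n)$. Lemma~\ref{lower} then gives
$P(S)/2\le\log\rho_1+C\epsilon$, for both choices of $S$.
\end{proof}

\subsection{Bounds for H\"older observables}

\begin{corollary}\label{holder}
For almost every $\omega$ and all $r>d/2$,
$$
\rho_*(r+d/2)\le\hat\rho(C^r)\le\rho_*(r)\,.
$$
If $T_0$ is an automorphism of the three-torus whose eigenvalues have moduli
$\lambda_1>\lambda_2>1>\lambda_3$, and $r>3/2$, then
$\rho_*(r)/Q(r)\to(\lambda_2/\lambda_1)^{1/2}<1$ as $\sigma\to0$, uniformly in
$\omega$.
\end{corollary}

\begin{proof}
For the first claim, use $H^{r+d/2+\epsilon}\subset C^r\subset H^{r-\epsilon}$.
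For the second, the topological entropy of $T_\omega$ is
$\log(\lambda_1\lambda_2)$, and the exponents of all its invariant measures
converge uniformly to the $\log\lambda_i$. So $Q(r)\to\lambda_2^{-r}$ and
$\rho_*(r)\to(\lambda_1\lambda_2)^{-1/2}\lambda_2^{1-r}$.
\end{proof}

\subsection{Proof of the square root cancellation}\label{proofup}

\begin{proof}[Proof of Lemma~\ref{upper}]
It suffices to prove the bound for almost every $\omega\in\UU$, with
$P=P(S_0)$ in place of $P(S)$. Indeed, for each rational $c$, the set
$\{P(S)<c\}$ is covered by countably many neighbourhoods $\UU$ centred at its
points.

We have $\|\KK^te_\alpha\|_{H^{-r}}\le C^{t+1}|\eta|^{-r}$. Since $2r>d$, this
settles the case $t=0$. It also lets us discard the indices with
$|\eta|>e^{C_1n}$, for a large constant $C_1$. From now on $\alpha$ ranges over
the remaining indices in $\OO(e^{\gamma n})$. A partition of unity at scale
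$\tau$ writes $\KK^t$ as a sum of $e^{o(n)}$ operators of the form
\eqref{decomp}. We consider one of them.

We first show that, for each word and all parameters of level $\ell$,
\begin{equation}\label{diag}
\sum_\alpha\|\KK_we_\alpha\|_*^2\le e^{C\gamma n}W(w)\,.
\end{equation}
Fix $\delta$, the chart of $\alpha$, and $\eta^-$. On each horizontal disc, the
change of variables $F$ gives
$$
\SS_\delta\KK_we_\alpha(x)=\int k_\delta\bigl(x^+-F(y)\bigr)\,a(y)\,
e^{\sqrt{-1}\,\eta^+\cdot y}\,dy\,,
$$
where $a$ does not depend on $\eta^+$, and $|a|\le Ce^{\gamma n}m(w)$ by (F3).
Apply Parseval's identity in $\eta^+$ and integrate over $x$. This yields
$$
\sum_{\eta^+}\|\SS_\delta\KK_we_\alpha\|_{L^2}^2\le
e^{C\gamma n}m(w)^2\delta^{-d_+}\,.
$$
By Lemmas~\ref{freq} and~\ref{escape}(2), a term is negligible unless
$|\eta|\le2e^{3\gamma n}/(\delta\Lambda(w))$. This restricts $\delta$, and it
leaves at most $e^{C\gamma n}(\delta\Lambda(w))^{-d_-}$ values of $\eta^-$. So
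the left-hand side of \eqref{diag} is at most
$$
e^{C\gamma n}m(w)^2\Lambda(w)^{-d_-}
\sum_{\delta\le2e^{3\gamma n}/\Lambda(w)}\delta^{2r-d}
\le e^{C'\gamma n}m(w)^2\Lambda(w)^{d_+-2r}\,,
$$
which proves \eqref{diag}.

Now expand $\EE\sum_\alpha\|\sum_w\KK_we_\alpha\|_*^2$ as a sum over pairs of
words. Pairs with an isolated position make a negligible contribution, by
Lemma~\ref{average}. By \eqref{diag}, the Cauchy--Schwarz inequality and
Lemma~\ref{count}, the other pairs contribute at most $e^{C\gamma n}e^{tP}$.
Use \eqref{norm}, and apply Markov's inequality with an extra factor
$e^{\gamma n}$. The claimed bound then fails, for some $t\le n$, with
conditional probability at most $ne^{-\gamma n}$. This is uniform in the frozen
parameters, so the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Proof of the lower bound}\label{prooflow}
We need many words with no close returns, and hence measures with positive
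entropy.

\begin{lemma}[Positive entropy suffices]\label{entropy}
For almost every $\omega$, the supremum in \eqref{P} may be restricted to
ergodic measures with positive entropy.
\end{lemma}

\begin{proof}
The exponents of an ergodic measure are approximated by those of periodic
orbits \cite[Theorem 1.4]{Ka}. So it is enough to approach the value of each
periodic orbit $\pi$. Let $x$ be homoclinic to $\pi$. Along the orbit of $x$,
let $G^+$ consist of the vectors whose forward exponent under $S$ is at most
$\chi_\pi$. Let $G^-$ consist of the vectors contracted under $S^{-1}$ at an
exponential rate larger than $\chi_\pi$. These spaces have complementary
dimensions.

Suppose that they are transverse. They then extend to a dominated splitting
over the orbit closure of $x$, and hence over the maximal invariant set in a
small neighbourhood of it. Horseshoes in that set carry ergodic measures $\nu$
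with positive entropy which converge to the measure on $\pi$. Both $J_\nu$ and
the mean of the exponents in $G^+\cap E^+$ are integrals of continuous
functions. So $J_\nu\to J_\pi$ and $\limsup\chi_\nu\le\chi_\pi$, as required.

There are countably many pairs $(\pi,x)$, and they have continuations in
$\omega$. It remains to check that transversality holds almost surely for one
pair, near one parameter. Choose a bump $\zeta_{\ell',z}$ which equals $1$ near
$x$ and whose support misses the rest of the orbit closure. Freeze all
parameters except the corresponding $(b,B)$. The piece $D^u$ of $W^u(\pi)$ near
$x$, and the piece $D^s$ of $W^s(\pi)$ near $T_\omega x$, both for $T_\omega$,
do not depend on $(b,B)$. The map
$(b,B)\mapsto(x,T_\omega x,B)\in D^u\times D^s\times\real^{d\times d}$ is a
local diffeomorphism: it is smooth because the homoclinic intersection is
transverse, and its inverse is obtained by solving for $b$. For fixed $x$ and
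$T_\omega x$, the map $B\mapsto DT_\omega(x)$ is an affine bijection. Our
condition says that $DT_\omega(x)$ sends one fixed subspace to a complement of
another. It fails only for a null set of $B$, and Fubini's theorem concludes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lower}]
Let $\omega^0$ satisfy the conclusion of Lemma~\ref{entropy}. As in
\S\ref{proofup}, it suffices to work in $\UU$ with $P=P(S_0)$, this time
covering almost all of each set $\{P(S)>c\}$.

\smallskip
\emph{Step 1: good words.} Choose an ergodic measure $\nu$ for $S_0$ with
$h_\nu>0$ and
\begin{equation}\label{nu}
h_\nu-2J_\nu-(2r-d_+)\chi\ge P-\gamma\,,\qquad\chi:=\chi_\nu\,.
\end{equation}
We use the refinement of Katok's theorem in \cite[\S3]{ACW}. It provides a
horseshoe $\Gamma$, conjugate to a transitive subshift of finite type, with
entropy $h>\max(h_\nu-\gamma,0)$ and a dominated splitting modelled on the
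Oseledets splitting of $\nu$. On each bundle, the uniform growth rates are
within $\gamma/2$ of the corresponding exponent.

By the cone field criterion, these bounds persist for $\omega\in\UU$ and for
orbit segments in a fixed neighbourhood of $\Gamma$. So a word $w$ of length
$n$ in this neighbourhood has $m(w)\ge e^{-(J_\nu+C\gamma)n}$. By (F2), the
inverse branches of its segments of length $j$ satisfy
\begin{equation}\label{DF}
ce^{-(\chi+\gamma)j}\le\|DF\|\le Ce^{-(\chi-\gamma)j}\,,\qquad
\|D^2F\|\le Ce^{-(\chi-2\gamma)j}\,.
\end{equation}
For the last bound, the chain rule estimates $\|D^2F\|$ by
$$
C\sum_i\|D(F_0\circ\cdots\circ F_{i-1})\|\,
\|D(F_{i+1}\circ\cdots\circ F_{j-1})\|^2\,.
$$

Consider the continuation of $\Gamma$ for $S'$, with its measure of maximal
entropy. Let $L$ be as in the proof of Lemma~\ref{count}. Two points of the
horseshoe within distance $3Ls$ have the same first $c\ell$ symbols. The
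probability that the $c\ell$ symbols starting at a given time copy those
starting at a given earlier time is $O(e^{-hc\ell})$. So, with probability
$1-o(1)$, the points of an orbit at times $0,\dots,n$ are pairwise more than
$3Ls$ apart. Choose $x_*$ and $y_*$ in a fixed $\tau^2$-net so that, with
probability at least $e^{-o(n)}$, the orbit moreover starts in $B(x_*,\tau^2)$
and ends in $B(y_*,\tau^2)$.

Cylinders of length $n+1$ have measure $O(e^{-hn})$. Picking at most one such
orbit in each cylinder, we get a set $\GG$ of orbit segments with
\begin{equation}\label{many}
\#\GG\ge e^{(h_\nu-2\gamma)n}\,.
\end{equation}
Two of these segments cannot stay $O(\tau)$-close, so they are
$\epsilon_0$-separated. We take $t=n$, and include $\GG$ in the family of words.
Its elements are the \emph{good} words. We choose $\theta_0=1$ on
$B(x_*,\tau/2)$ and $\theta_1=1$ on $B(y_*,\tau/2)$.

We claim that \emph{if $v$ is good and $w\ne v$ is a word, then the pair $(v,w)$
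has an isolated position in $v$}. Otherwise each $v_j$, including the two ends,
is within $s$ of some $w_i$. Distinct values of $j$ need distinct values of $i$,
so each $w_i$ is within $s$ of some $v_j$. If $w_i$ is within $s$ of $v_i$, then
$w_{i+1}$ is within $Ls$ of $v_{i+1}$. The point of $v$ within $s$ of $w_{i+1}$
must then be $v_{i+1}$. By induction $w$ stays $s$-close to $v$, which is
impossible.

\smallskip
\emph{Step 2: the diagonal.} Put
$$
R=e^{\epsilon n}\,,\qquad\delta=R^{-1}e^{-(\chi+3\gamma)n}\,,\qquad
\Xi=\delta^{-d_+}R^{-2d_+}e^{(P+(2r-d_+)\chi)n}\,.
$$
Fix a smooth nonzero $f\ge0$ supported in the unit ball of $\real^{d_+}$. In a
chart translated so that $y_*=0$, define
$$
\varphi_\eta(y)=\theta_{y_*}(y)f(Ry^+)e^{\sqrt{-1}\,\eta\cdot y^+}\,,\qquad
\eta\in\tfrac Rd\integer^{d_+},\quad
e^{\gamma n}\le\frac{|\eta|}R\le e^{5\gamma n}\,.
$$
There are at most $e^{C\gamma n}$ such $\eta$. Integration by parts shows that
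$\varphi_\eta$ and $\theta_1\varphi_\eta$ are $|\eta|/2$-outgoing. Write
$$
u_w^\eta=\SS_\delta\KK_w\varphi_\eta\,,\qquad
c_w=\delta^{-d_+/2}R^{-d_+}m(w)\,.
$$
By (F3), on each horizontal disc $D$,
\begin{equation}\label{mass}
\int_D|\KK_w\varphi_\eta|\,dx^+\le Ce^{\gamma n}R^{-d_+}m(w)\,,
\quad\text{and so}\quad\|u^\eta_w\|_{L^2}\le Ce^{\gamma n}c_w\,.
\end{equation}
By Lemmas~\ref{freq} and~\ref{escape}(2), $u_w^\eta$ is negligible unless
$\Lambda(w)\le e^{(\chi+6\gamma)n}$. In upper bounds we may keep only these
words. For them, Lemma~\ref{count} gives
\begin{equation}\label{paired}
\sum_{(w^1,\dots,w^q)\ {\rm paired}}c_{w^1}\cdots c_{w^q}\le
e^{C\gamma n}\,\Xi^{q/2}\,,\qquad q=2,4\,.
\end{equation}

Let $v$ be good, and let $D$ pass within $\tau^2$ of $x_*$. By (F1), all the
cutoffs equal $1$ along the orbit of $F(y)$ when $|y|\le1/R$. So the Fourier
transform of the restriction of $\KK_v\varphi_\eta$ to $D$ is
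$$
I_\eta(\xi)=\int f(Ry)\,\Delta(y)\,
e^{\sqrt{-1}\,(\eta\cdot y-\xi\cdot F(y))}\,dy\,.
$$
Choose $c$ so that $|\hat k|\ge1/2$ on the ball of radius $c$. By \eqref{DF}, a
fixed proportion of the $\xi$ with $|\xi|\le c/\delta$ satisfy
$$
c'Re^{2\gamma n}\le|DF(0)^{tr}\xi|\le CRe^{4\gamma n}\,.
$$
For each such $\xi$, one of our $\eta$ is within $R/2$ of $DF(0)^{tr}\xi$. On
$|y|\le1/R$, the phase then differs from its value at $0$ by at most
$1/2+CR^{-1}e^{5\gamma n}<1$. Since $f\Delta\ge0$, we get
$|I_\eta(\xi)|\ge c''e^{-\gamma n}R^{-d_+}m(v)$. Apply Plancherel's theorem, and
integrate over the discs $D$, which have transverse measure $e^{-o(n)}$. This
gives $\sum_\eta\|u_v^\eta\|_{L^2}^2\ge e^{-C\gamma n}c_v^2$. By \eqref{nu} and
\eqref{many}, for all parameters of level $\ell$,
\begin{equation}\label{Y0}
Y_0:=\sum_\eta\sum_{v\in\GG}\|u_v^\eta\|_{L^2}^2\ge e^{-C\gamma n}\,\Xi\,.
\end{equation}

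\smallskip
\emph{Step 3: two branches seldom overlap.} We show that
\begin{equation}\label{overlap}
\EE|\langle u_w^\eta,u_v^\eta\rangle|^2\le e^{C\gamma n}R^{-1}c_w^2c_v^2\,,
\qquad v\in\GG,\quad w\ne v\,.
\end{equation}
Apply Lemma~\ref{average} at an isolated position of $(v,w)$ lying in $v$. Let
$b$ be the resulting parameter, and let $K_j$ be the factor of $\KK_v$ in which
it occurs. Let $v'=(v_0,\dots,v_j)$ and $v''=(v_{j+1},\dots,v_n)$. All factors
are positive operators, and the kernel of $\RR$ is at most $e^{o(n)}$. The first
bound in \eqref{mass} also holds for the segment $v''$. Therefore
$$
\EE_b|\KK_v\varphi_\eta|\le
e^{C\gamma n}R^{-d_+}m(v'')\;\theta_0K_0\cdots K_{j-1}1\,.
$$

Let $F$ be the inverse branch of $v'$ into a horizontal disc $D$, and let
$D'\subset D$ be a ball of radius $O(\delta)$. By \eqref{DF}, on each ball of
radius $e^{-4\gamma n}$ in the domain of $F$, one fixed entry of $DF$ has
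modulus at least $ce^{-(\chi+\gamma)j}$. Integrating first in the corresponding
direction, we see that the proportion of this ball which $F$ sends into $D'$ is
at most $C\delta e^{(\chi+5\gamma)n}=Ce^{2\gamma n}R^{-1}$. With (F3) and
$m(v')m(v'')=m(v)$, this gives
$$
\int_{D'}\EE_b|\KK_v\varphi_\eta|\,dx^+\le e^{C\gamma n}R^{-1-d_+}m(v)\,.
$$
The kernel of $\SS_\delta^*\SS_\delta$ is $O(\delta^{-d_+})$, and is supported
within $O(\delta)$ of the diagonal. Since $\KK_w\varphi_\eta$ does not depend on
$b$, the first bound in \eqref{mass} yields
$\EE_b|\langle u_w^\eta,u_v^\eta\rangle|\le e^{C\gamma n}R^{-1}c_wc_v$. The
second bound in \eqref{mass} then gives \eqref{overlap}.

\smallskip
\emph{Step 4: conclusion.} Let $u^\eta=\sum_wu_w^\eta$ and
$u^\eta_\GG=\sum_{v\in\GG}u_v^\eta$. Then
$$
\sum_\eta\langle u^\eta,u^\eta_\GG\rangle=Y_0+\sum_\eta Y^\eta\,,\qquad
Y^\eta=\sum_{v\in\GG}\sum_{w\ne v}\langle u_w^\eta,u_v^\eta\rangle\,.
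$$
Expand $\EE|Y^\eta|^2$ over quadruples of words. Those with an isolated position
make a negligible contribution, by Lemma~\ref{average}. For the paired ones, use
the Cauchy--Schwarz inequality, \eqref{overlap} and \eqref{paired}. Expand
$\EE\|u^\eta_\GG\|^2_{L^2}$ over pairs in the same way, using \eqref{mass}. We
obtain
$$
\EE|Y^\eta|^2\le e^{C\gamma n}R^{-1}\Xi^2\,,\qquad
\EE\|u^\eta_\GG\|_{L^2}^2\le e^{C\gamma n}\,\Xi\,.
$$
Recall \eqref{Y0}, and that $\gamma$ is small compared with $\epsilon$. By
Markov's inequality, outside an event of exponentially small probability,
$$
\Bigl|\sum_\eta Y^\eta\Bigr|\le\frac{Y_0}2\,,\qquad
\sum_\eta\|u_\GG^\eta\|_{L^2}^2\le e^{C\gamma n}\,\Xi\,.
$$
By the Cauchy--Schwarz inequality, some $\eta$ then satisfies
$\|u^\eta\|_{L^2}^2\ge e^{-C\gamma n}\Xi$. By the Borel--Cantelli lemma, this
happens for all large $n$, for almost every $\omega\in\UU$.

Take $\varphi=\theta_1\varphi_\eta$ and $\Omega=2e^{\gamma n}/\delta$. Then
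$\|\varphi\|_{H^r}\le e^{C\epsilon n}$, and
$u^\eta=\SS_\delta\theta_0\KK^n\varphi$. By Lemma~\ref{escape}(1),
$({\rm Id}-Q_\Omega)\KK^n\varphi$ is $\Omega/2$-outgoing, so its image under
$\SS_\delta\theta_0$ is negligible. Hence
$$
\|Q_\Omega\KK^n\varphi\|_{L^2}\ge e^{-C\gamma n}\,\Xi^{1/2}
\ge\Omega^re^{nP/2-C\epsilon n}\,.\qedhere
$$
\end{proof}

\appendix
\section{Optimal Banach spaces}

Let $E=C^r$ or $E=H^r$, with $r>0$. Let $E'$ be the Banach space of
distributions $u$ with $|\langle u,\psi\rangle|\le C\|\psi\|_E$ for all smooth
$\psi$. For $E=C^r$, these are the distributions of order at most $r$. The
operator $\LL$ is bounded on $E$ and on $E'$.

\begin{theorem}\label{banach}
For every transitive $C^\infty$ Anosov diffeomorphism,
$$
\hat\rho(E)=\inf_\BB\rho_{ess}(\LL|_\BB)\,,
$$
where $\BB$ ranges over the Banach spaces with continuous inclusions
$E\subset\BB\subset E'$ on which $\LL$ is bounded.
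\end{theorem}

\begin{proof}
Suppose that $\rho>\rho_{ess}(\LL|_\BB)$. Let $p$ be the characteristic
polynomial of $\LL$ on the finite-dimensional spectral subspace for
$\{|z|\ge\rho\}$. Then \eqref{def} holds for smooth $\psi$, and for all
$\psi\in E$ by mollification.

Conversely, assume \eqref{def}. The elements of $E'$ for which
$$
\|u\|_\BB=\|u\|_{E'}+\sup_{n\ge0}\rho^{-n}\|p(\LL)\LL^nu\|_{E'}
$$
is finite form a Banach space, which contains $E$ continuously. Let $\BB$ be the
closure of $E$ in it. By construction $\LL$ is bounded on $\BB$, and
$\|p(\LL)\LL^n\|_{\BB\to\BB}\le C\rho^n$. By the spectral mapping theorem, each
spectral value $z_0$ with $|z_0|>\rho$ is a root of $p$. It remains to show that
its Riesz projector $\Pi$ has finite rank.

For smooth $\varphi$, the distribution $\Pi\varphi$ is the residue at $z_0$ of
the continuation of $\sum_nz^{-n-1}\LL^n\varphi$. By (R), it lies in a
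finite-dimensional space $\mathcal V$ which does not depend on $\varphi$. Any
$\varphi\in E$ is the $L^2$ limit of smooth functions $\varphi_j$ which are
bounded in $E$. By Runge's theorem, $\Pi$ is a limit of polynomials in $\LL$ for
the operator norm of $\BB$. Hence $\Pi\varphi_j\to\Pi\varphi$ as distributions,
and $\Pi\varphi\in\mathcal V$. Since $E$ is dense in $\BB$, the range of $\Pi$
is contained in $\mathcal V$. Thus $\rho_{ess}(\LL|_\BB)\le\rho$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier, and A. Wilkinson, \emph{$C^1$ density of
stable ergodicity}, Adv. Math. \textbf{379} (2021).

\bibitem{AGT} A. Avila, S. Gou\"ezel, and M. Tsujii, \emph{Smoothness of
solenoidal attractors}, Discrete Contin. Dyn. Syst. \textbf{15} (2006).

\bibitem{B} V. Baladi, \emph{Anisotropic Sobolev spaces and dynamical transfer
operators: $C^\infty$ foliations}, Contemp. Math. \textbf{385} (2005).

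\bibitem{BT} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum
for hyperbolic diffeomorphisms}, Contemp. Math. \textbf{469} (2008);
arXiv:math/0606434.

\bibitem{Be} M. V. Berry, \emph{Semiclassical theory of spectral rigidity},
Proc. Roy. Soc. London Ser. A \textbf{400} (1985).

\bibitem{BKL} M. Blank, G. Keller, and C. Liverani,
\emph{Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity
\textbf{15} (2002).

\bibitem{CE} P. Collet and J.-P. Eckmann, \emph{Liapunov multipliers and decay
of correlations in dynamical systems}, J. Stat. Phys. \textbf{115} (2004).

\bibitem{CI} P. Collet and S. Isola, \emph{On the essential spectrum of the
transfer operator for expanding Markov maps}, Comm. Math. Phys. \textbf{139}
(1991).

\bibitem{FRS} F. Faure, N. Roy, and J. Sj\"ostrand, \emph{Semi-classical
approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J.
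\textbf{1} (2008).

\bibitem{FW} F. Faure and T. Weich, \emph{Global normal form and asymptotic
spectral gap for open partially expanding maps}, Comm. Math. Phys. \textbf{356}
(2017).

\bibitem{Go} L. Gossart, \emph{Flat traces for a random partially expanding
map}, Nonlinearity \textbf{33} (2020).

\bibitem{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov
systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem{GLa} V. M. Gundlach and Y. Latushkin, \emph{A sharp formula for the
essential spectral radius of the Ruelle transfer operator on smooth and H\"older
spaces}, Ergodic Theory Dynam. Systems \textbf{23} (2003).

\bibitem{HK} B. R. Hunt and V. Kaloshin, \emph{Prevalence}, Handbook of
Dynamical Systems, vol.~3, Elsevier, 2010.

\bibitem{Ka} B. Kalinin, \emph{Liv\v{s}ic theorem for matrix cocycles}, Ann. of
Math. \textbf{173} (2011).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern
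Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic
diffeomorphisms of finite smoothness}, Nonlinearity \textbf{12} (1999).

\bibitem{ZL} J. Ziv and A. Lempel, \emph{A universal algorithm for sequential
data compression}, IEEE Trans. Inform. Theory \textbf{23} (1977).

\end{thebibliography}
\end{document}
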